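\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
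\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\title{Global deformations of the moduli spaces of vector bundles on smooth projective curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every K\"ahler deformation, small or large, of the moduli space of stable vector bundles of coprime rank and degree with fixed determinant on a complex curve of genus at least three is again such a moduli space. This is the global form of a theorem of Narasimhan and Ramanan. The minimal rational curves through a general point of a smooth limit recover a smooth limit curve and an extension of the universal bundle. A divisibility argument shows that these rational curves remain Hecke curves for the extended bundle, which identifies the limit. As an application, a family of these moduli spaces acquires a smooth filling after base change only when the family of curves does, even if its cohomological monodromy is trivial.
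\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The global deformation problem for a class of projective manifolds asks whether a connected smooth family with one member in the class has all of its members in the class. Infinitesimal methods control the nearby members, and the difficulty lies in the limits. In this paper, we solve this problem for the smooth moduli spaces of vector bundles of coprime rank and degree on curves of genus at least three.

The first results concern homogeneous spaces. Siu \cite{Siu89} proved that a smooth limit of projective spaces is a projective space, and Hwang \cite{Hwa95} treated quadrics. Hwang--Mok \cite{HM98,HM05} used minimal rational curves to prove rigidity under K\"ahler deformation for rational homogeneous spaces of Picard number one, with one exception found by Pasquier--Perrin \cite{PP10}. Fu--Li \cite{FL} proved the rigidity of wonderful group compactifications under Fano deformation. For manifolds with moduli, new smooth limits are common. For example, a hypersurface of composite degree can specialize to a cyclic cover of a hypersurface of smaller degree; see \cite{Mor75}.

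Let $C$ be a smooth projective complex curve of genus $g\geq2$, and fix coprime integers $r\geq2$ and $d$. The moduli space $M_C(r,L)$ of stable bundles of rank $r$ with determinant $L$ of degree $d$ is a Fano manifold of Picard number one. It determines $C$, by the theorems of Mumford--Newstead \cite{MN68}, Tyurin \cite{Tyu70}, and Narasimhan--Ramanan \cite{NR75}. In the last of these papers, Narasimhan--Ramanan also identified the local deformation space of $M_C(r,L)$ with that of $C$. Thus every \emph{small} deformation of $M_C(r,L)$ is the moduli space of a nearby curve.

This leaves the question of limits. As far as we know, it has been answered only for $g=r=2$. In that case the moduli spaces are the smooth intersections of two quadrics in $\PP^5$ \cite{New68}, and one can appeal to the classification of Fano threefolds of index two \cite{Isk77}. In general there are two possibilities to exclude. The curves could have a smooth limit while the moduli spaces jump to some other Fano manifold. The curves could also degenerate to a reducible curve of compact type while the moduli spaces have a smooth limit. Cohomological monodromy detects neither. Moreover, $M_C(r,L)$ has no nonzero vector fields, so there are no automorphisms to carry to the limit, as there are in the homogeneous case.

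Throughout this paper, we assume that $r\geq2$, $\gcd(r,d)=1$, and
\begin{equation}\label{eq:range}
g\geq3,\qquad\text{or}\qquad g=2\ \text{ and }\ d\not\equiv\pm1\pmod r.
\end{equation}
Our argument does not cover $g=2$, $r\geq3$, $d\equiv\pm1\pmod r$; see Remark~\ref{rem:genus-two}. We call a complex manifold a \emph{moduli space of type $(g,r,d)$} if it is isomorphic to $M_C(r,L)$ for a smooth curve $C$ of genus $g$ and a line bundle $L$ of degree $d$. The isomorphism class depends on $L$ only through $d$. Our main result is the following.

\begin{theorem}[Global deformations]\label{thm:main}
Let $(g,r,d)$ be as above.
\begin{enumerate}
\item Let $\cX\to S$ be a smooth projective morphism to a connected scheme of finite type over $\CC$, or a proper holomorphic submersion with K\"ahler fibres onto a connected complex manifold. If one fibre is a moduli space of type $(g,r,d)$, then so is every fibre.

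\item Let $B$ be a smooth complex curve, let $0\in B$, and put $B^*=B\setminus\{0\}$. Let $\cC\to B$ be a family of stable curves of genus $g$ whose restriction $\cC^*\to B^*$ is smooth, and let $\cL$ be a line bundle of relative degree $d$ on $\cC^*$. Suppose that $M_{\cC^*/B^*}(r,\cL)$ extends to a smooth projective family $\cX\to B$. Then $C_0$ is smooth, and $X_0\cong M_{C_0}(r,L_0)$ with $\deg L_0=d$.
\end{enumerate}
\end{theorem}

The first part follows from the second and the theorem of Narasimhan--Ramanan. The proof of the second part has three steps, which we now outline.

\subsubsection{The limit curve}
The rational curves of least degree through a general point $[E]\in M_C(r,L)$ are the Hecke curves of Narasimhan--Ramanan \cite{NR78}, by a theorem of Sun \cite{Sun05}. They have degree $r$ and are parametrized by a flag bundle $\Fl(E)\to C$. This description and its use in recovering $C$ are due to Hwang \cite{Hwa00}, Hwang--Ramanan \cite{HR04}, and Sun. As in the method of Hwang--Mok, surveyed in \cite{Hwa01}, the spaces of minimal rational curves along a general section of $\cX\to B$ form a smooth projective family. The Albanese map of this family shows that $C_0$ is smooth.

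\subsubsection{The limit bundle}
The universal bundle has many reflexive extensions to $\cC\times_B\cX$, one for each lattice at the generic point of $C_0\times X_0$. We let the minimal rational curves select the lattice. Results of Kebekus \cite{Keb02} and Wi\'sniewski \cite{Wis91} show that the flag varieties do not degenerate at that point. They therefore determine an extension $\cE$. Nothing is known at this stage about the stability of the limiting bundles, or even about whether they vary along $X_0$.

\subsubsection{Hecke curves in the limit}
The main step is to restrict $\cE$ to the generic minimal rational curve $R$ of $X_0$. We show that either $R$ is a Hecke curve for $\cE$, or $\cE$ fails to be locally free over exactly one point of $R$. The second alternative produces a divisor on $X_0$ which meets $R$ once. This is impossible, because all such intersection numbers are divisible by $r$. This step plays the role which the exclusion of vector group compactifications plays in \cite{FL}. Since Hecke directions span the deformation space of any bundle, the limiting bundles form a versal family, and $X_0$ is the moduli space of $C_0$.

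\subsubsection{Applications}
The theorem gives the complete classification of a deformation class, and a criterion for good reduction.

\begin{corollary}\label{cor:classification}
The assignment $C\mapsto M_C(r,L)$ is a bijection from the set of isomorphism classes of smooth curves of genus $g$ onto a full deformation class of compact K\"ahler manifolds. If $\cX\to\Delta$ is a smooth family of compact K\"ahler manifolds over a disc and $X_b\cong M_C(r,L)$ for all $b\neq0$, then $X_0\cong M_C(r,L)$.
\end{corollary}

\begin{corollary}\label{cor:filling}
Let $\cC\to B$ and $\cL$ be as in Theorem~\ref{thm:main}(2). The family $M_{\cC^*/B^*}(r,\cL)$ has a smooth projective filling at $0$ after some finite base change if and only if $C_0$ is smooth. In particular, if $C_0$ is reducible of compact type, there is no such filling, although the local monodromy on the integral cohomology of the moduli space is trivial.
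\end{corollary}

\subsection{Structure of the paper}
Section~\ref{sec:hecke} collects the properties of Hecke curves that we need. Section~\ref{sec:limit} constructs the limit curve and the extension of the universal bundle. Section~\ref{sec:theorem} restricts this extension to the generic minimal rational curve, and proves the theorem and its corollaries.

\subsection{Notation}
Varieties are complex unless another base field is specified, and projective spaces parametrize lines. For a vector space $V$ of dimension $r$, we write $\Fl(V)$ for the variety of flags $\ell\subseteq H\subset V$ consisting of a line and a hyperplane. Thus $\Fl(V)=\PP(V)$ when $r=2$. We put
$$\cO(-1,-1):=\cHom(V/H,\ell)\subset\fsl(V)\otimes\cO_{\Fl(V)}.$$
The nonzero vectors in this line bundle are the nilpotent endomorphisms of rank one, and they span $\fsl(V)$. One has $H^0(\cO(1,1))=\fsl(V)^\vee$ and $\omega_{\Fl(V)}\cong\cO(-1,-1)^{\otimes(r-1)}$. We use the same notation for vector bundles and free modules. The sheaf of trace-free endomorphisms of $E$ is $\cEnd_0(E)$.

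The space $M=M_C(r,L)$ is a fine moduli space of dimension $n=(r^2-1)(g-1)$, with tangent spaces $H^1(C,\cEnd_0(E))$. By \cite{Ram73},
\begin{equation}\label{eq:picard}
\Pic(M)=H^2(M,\ZZ)=\ZZ\Theta,\qquad -K_M=2\Theta,
\end{equation}
with $\Theta$ ample. The \emph{degree} of a curve on $M$, or on a deformation of $M$, is half of its anticanonical degree. A nonconstant map $f:\PP^1\to X$ to a smooth variety is \emph{free} if $f^*T_X$ is globally generated.

\section{Hecke curves}\label{sec:hecke}
In this section, $k$ is a field of characteristic zero and $C/k$ is a smooth projective geometrically connected curve of genus $g$. The results are known; see \cite{NR78,Hwa00,HR04,Sun05}. We include proofs because we will also use Hecke families whose members are not known to be stable.

\subsection{Hecke families}

\begin{definition}
A vector bundle $\cG$ of rank $r$ on $C\times\PP^1$ is a \emph{Hecke family} if, after tensoring by a line bundle from $\PP^1$, it fits into an exact sequence
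\begin{equation}\label{eq:hecke}
0\to\cG\to\pr_C^*E'\to\cO_{\{p\}\times\PP^1}(1)\to0
\end{equation}
for a vector bundle $E'$ on $C$ and a point $p\in C(k)$.
\end{definition}

For a vector bundle $E$ on $C$ and $p\in C(k)$, let
$$\delta_p:\fsl(E_p)\otimes T_pC\to H^1(C,\cEnd_0(E))$$
be the boundary map associated with the inclusion $\cEnd_0(E)\subset\cEnd_0(E)(p)$. Its Serre dual is, up to sign, the evaluation at $p$ of trace-free Higgs fields $\theta\in H^0(C,\cEnd_0(E)\otimes K_C)$.

\begin{lemma}\label{lem:hecke}
The following statements hold.
\begin{enumerate}
\item The sequence \eqref{eq:hecke} is canonically determined by $\cG$. In particular, a bundle which is a Hecke family over $\bar k$ is a Hecke family over $k$.
\item Let $E$ be a vector bundle of rank $r$. Hecke families with a marked point $y\in\PP^1(k)$ and an identification $\cG_y\cong E$, taken up to twist and reparametrization, correspond bijectively to the $k$-points $(p,\ell\subseteq H)$ of $\Fl(E)$.
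\item Under this correspondence $T_y\PP^1=\Hom(E_p/H,\ell)\otimes T_pC$, and the Kodaira--Spencer map of $\cG$ at $y$ is, up to sign, the restriction of $\delta_p$.
\end{enumerate}
The constructions in \textup{(2)} and \textup{(3)} are compatible with families.
\end{lemma}

\begin{proof}
The twist in \eqref{eq:hecke} is fixed by requiring $\cG$ to be trivial on the general fibre of $\pr_C$. Dualizing gives
$$0\to\pr_C^*E'^\vee\to\cG^\vee\to\cO_{\{p\}\times\PP^1}(-1)\to0.$$
Thus $E'^\vee=\pr_{C*}\cG^\vee$ and the first map is the adjunction map. This proves (1).

The surjection in \eqref{eq:hecke} is given by a surjective linear map $E'_p\to H^0(\PP^1,\cO(1))$. Let $E''$ be the kernel of the induced map on $E'$. Then $\PP^1$ is the variety of lines in the plane $E'/E''$, and the members of the family are the sheaves lying strictly between $E''$ and $E'$. For such a member $E$, set
\begin{equation}\label{eq:flag}
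\ell:=\ker(E_p\to E'_p),\qquad H:=\im(E''_p\to E_p).
\end{equation}
The inclusion $E'(-p)\subseteq E''$ gives $\ell\subseteq H$. Conversely, a flag determines $E''$ as the inverse image of $H$ in $E$, and $E'(-p)$ as the inverse image of $\ell$. This proves (2).

Finally, $T_y\PP^1=\Hom(E/E'',E'/E)=\Hom(E_p/H,\ell\otimes T_pC)$. Choose a local parameter $z$ and a trivialization of $E$ near $p$, and let $N$ be a constant matrix with image $\ell$ and kernel $H$. In an affine coordinate $u$ centred at $y$, the member with parameter $u$ equals $E$ away from $p$ and equals $(1+uN/z)E$ near $p$. Its derivative at $u=0$ is the class of the principal part $N/z$, which proves (3).
\end{proof}

\subsection{Rational curves of minimal degree}
In this subsection, $k$ is algebraically closed. For a subsheaf $F$ of a bundle $E$ of rank $r$ and degree $d$, put $s(F):=d\rank F-r\deg F$. Following \cite{NR78}, we call $E$ \emph{$(1,1)$-stable} if $s(F)>r$ whenever $0<\rank F<r$. This is an open condition in families.

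\begin{lemma}\label{lem:general}
A general point of $M_C(r,L)$ is $(1,1)$-stable. If one member of a Hecke family is $(1,1)$-stable, then all of its members are stable.
\end{lemma}

\begin{proof}
For a general $E$, every subsheaf $F$ of rank $j$ satisfies $s(F)\geq j(r-j)(g-1)$; see \cite{Lan83}. For $0<j<r$ we also have $s(F)\equiv jd\not\equiv0\pmod r$, so it is enough to show $s(F)\geq r$. If $g\geq3$, then $s(F)\geq2(r-1)\geq r$. If $g=2$, then \eqref{eq:range} forces $r\geq5$, and $j(r-j)\geq r$ for $2\leq j\leq r-2$. For $j=1$ or $j=r-1$, we have $s(F)\geq r-1$ and $s(F)\equiv\pm d\not\equiv-1\pmod r$. This proves the first assertion.

Let $E$ and $E_1$ be members of a Hecke family, with $E$ being $(1,1)$-stable. The sheaf $E_1/(E_1\cap E)$ has length at most one. For $F\subset E_1$ with $0<\rank F<r$, we therefore have $s(F)\geq s(F\cap E)-r>0$.
\end{proof}

\begin{proposition}[Sun]\label{prop:sun}
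Let $f:\PP^1\to M_C(r,L)$ be a nonconstant map whose image contains a $(1,1)$-stable point. Then $\deg f\geq r$, with equality if and only if $f$ is given by a Hecke family.
\end{proposition}

\begin{proof}
We follow \cite{Sun05}. Let $\cG$ be a family on $C\times\PP^1$ inducing $f$. Grothendieck--Riemann--Roch for $\cEnd_0(\cG)$ gives
\begin{equation}\label{eq:degree}
\deg f=\tfrac12c_1(\cG)^2-r\ch_2(\cG).
\end{equation}
In particular, a Hecke family has degree $r$.

If $\cH$ is a torsion-free sheaf which is trivial on the general fibre of $\pr_C$, then $\pr_{C*}\cH(-1)=0$ and $R^1\pr_{C*}\cH(-1)$ has finite length. By Riemann--Roch this length is $c_2(\cH)$, so $c_2(\cH)\geq0$.

Let $a_1>\dots>a_m$ be the degrees occurring in the splitting of $\cG$ on the general fibre of $\pr_C$. Extend the Harder--Narasimhan filtration of the generic fibre to a filtration $0=\cG_0\subset\dots\subset\cG_m=\cG$ by saturated subsheaves. Let $r_i$ be the rank of $\cG_i/\cG_{i-1}$, let $d_i$ be its degree along $C$, and put $n_i=c_2((\cG_i/\cG_{i-1})(-a_i))\geq0$. Then $c_1(\cG)^2=2d\sum r_ia_i$ and $\ch_2(\cG)=\sum(a_id_i-n_i)$. For general $y\in\PP^1$, formula \eqref{eq:degree} becomes
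$$\deg f=\sum_{i=1}^{m-1}(a_i-a_{i+1})\,s\bigl(\cG_i|_{C\times\{y\}}\bigr)+r\sum_{i=1}^mn_i.$$
The general member is $(1,1)$-stable. Hence $0<\deg f\leq r$ forces $m=1$ and $n_1=1$, and then $\deg f=r$.

In that case, twist so that $a_1=0$. Since $c_2(\cG)=1$, the bundle $\cG$ is not pulled back from $C$. It is therefore nontrivial on some fibre, and there is a surjection $\cG^\vee\to\cO_{\{p\}\times\PP^1}(-b)$ with $b\geq1$. Its kernel is locally free with $c_2=1-b\geq0$, so $b=1$. The kernel is trivial on every fibre, since otherwise a second modification would have negative $c_2$. Thus the kernel is pulled back from $C$, and dualizing gives \eqref{eq:hecke}.
\end{proof}

\begin{remark}\label{rem:genus-two}
Condition \eqref{eq:range} is used only in Lemma~\ref{lem:general}. If $g=2$ and $d\equiv\pm1\pmod r$, a general bundle has a subbundle with $s(F)=r-1$. Lines in the corresponding extension spaces then have degree $r-1$, and Hecke curves are no longer minimal.
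\end{remark}

\section{Recovering the curve and the bundle on a smooth limit}\label{sec:limit}
In this section, we begin the proof of Theorem~\ref{thm:main}(2). Its conclusion is unaffected by shrinking $B$ around $0$ or by a finite base change, so we may work in the following situation.

\begin{setup}\label{setup}
Let $B$ be a smooth connected affine curve, and let $t$ be a function on $B$ whose divisor is the point $0$. Let $\cC\to B$ be a family of stable curves of genus $g$, smooth over $B^*$. Let $\cX\to B$ be smooth and projective, with restriction $\cX^*=M_{\cC^*/B^*}(r,\cL)$ over $B^*$. We assume that there is a universal bundle $\cE^*$ on $\cC^*\times_B\cX^*$.
\end{setup}

The fibres of $\cX\to B$ are diffeomorphic. By \eqref{eq:picard}, the group $H^2(X_0,\ZZ)$ is generated by half of the anticanonical class, and a relatively ample class is a positive multiple of this generator. Thus $X_0$ is Fano, and
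\begin{equation}\label{eq:divisible}
Z\cdot R\equiv0\pmod r\qquad\text{for every divisor $Z$ and every curve $R$ of degree $r$ on $X_0$.}
\end{equation}

\subsection{The relative family of minimal rational curves}

\begin{construction}
Let $\cK$ be the open part of the space of stable maps $\overline{\cM}_{0,0}(\cX/B,r)$ which parametrizes free maps $\PP^1\to X_b$ of degree $r$. Let $\cU\subset\overline{\cM}_{0,1}(\cX/B,r)$ be its universal curve. By freeness, $\cK\to B$ and the evaluation map $\ev:\cU\to\cX$ are smooth; see \cite[II.1.7 and II.3.5]{Kol96}.

Let $\cX^\circ\subset\cX$ be the complement of the image of $\overline{\cM}_{0,1}(\cX/B,r)\setminus\cU$, and put $\cU^\circ=\ev^{-1}(\cX^\circ)$. Then $\cX^\circ$ is open and $\cU^\circ\to\cX^\circ$ is proper. Finally, let $\cX'\subset\cX^\circ\cap\cX^*$ be the open set of $(1,1)$-stable points.
\end{construction}

\begin{proposition}\label{prop:family}
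The following statements hold.
\begin{enumerate}
\item The spaces $\cK$ and $\cU$ are smooth quasi-projective schemes, and $\cX^\circ$ meets every fibre of $\cX\to B$.
\item The Hecke construction gives an isomorphism $\Fl(\cE^*)|_{\cC\times_B\cX'}\xrightarrow{\sim}\ev^{-1}(\cX')$.
\item The morphism $\cU^\circ\to\cX^\circ$ is smooth, projective, and surjective, with connected fibres. The schemes $\cU$, $\cU_0$, and $\cK_0$ are irreducible.
\end{enumerate}
\end{proposition}

\begin{proof}
The deformations of a free rational curve in any fibre sweep out an open subset of $\cX$. Some of them therefore pass through $(1,1)$-stable points. By Proposition~\ref{prop:sun}, every free rational curve in every fibre has degree at least $r$. In particular, a free map of degree $r$ is birational onto its image and has no automorphisms. This proves the first assertion of (1).

Every rational curve of degree at most $r$ through a general point $x\in X_b$ is free \cite[II.3.11]{Kol96}. Consider a one-pointed stable map of degree $r$ which sends the marking to $x$. Some noncontracted component passes through $x$. It is free and so has degree $r$, and all other components are contracted. Since there is only one marking, stability forces the domain to be irreducible. Hence $x\in\cX^\circ$, which completes (1).

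Lemmas~\ref{lem:hecke} and~\ref{lem:general} define the morphism in (2). It is bijective on closed points by Lemma~\ref{lem:hecke} and Proposition~\ref{prop:sun}. A bijective morphism of smooth complex varieties is an isomorphism.

For (3), the morphism $\cU^\circ\to\cX^\circ$ is smooth and projective over an irreducible base. By (2), its fibres over the nonempty open set $\cX'$ are nonempty and connected, so all of its fibres are. Thus $\cU^\circ$ and its special fibre are irreducible. They are dense in $\cU$ and $\cU_0$ because $\ev$ is smooth. Finally, $\cK_0$ is the image of $\cU_0$.
\end{proof}

Put $\cT:=T_{\cU/\cK}$, and let $d\ev:\cT\to\ev^*T_{\cX/B}$ be the derivative along the curves. The family $\cK_0$ is a covering family of rational curves of minimal degree on $X_0$. We use two general facts about such a family.

\begin{theorem}[Kebekus, Mori]\label{thm:tangent}
The following statements hold.
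\begin{enumerate}
\item For general $x\in X_0$, the map $d\ev$ vanishes nowhere on $\cU_x$, and the resulting tangent morphism $\tau_x:\cU_x\to\PP(T_xX_0)$ is finite.
\item For general $[f]\in\cK_0$, one has $f^*T_{X_0}\cong\cO(2)\oplus\cO(1)^{\oplus a}\oplus\cO^{\oplus b}$ for some $a,b\geq0$. The summand $\cO(2)$ is the image of $T_{\PP^1}$.
\end{enumerate}
\end{theorem}

The first statement is \cite[Theorems~3.3 and~3.4]{Keb02}, and the second is \cite[IV.2.9]{Kol96}. By properness, the tangent map $\tau:\cU\dashrightarrow\PP(T_{\cX/B})$ is a finite morphism over a neighbourhood in $\cX^\circ$ of the generic point of $X_0$, and there $\cT=\tau^*\cO(-1)$.

\subsection{The limit curve}

\begin{proposition}\label{prop:curve}
The curve $C_0$ is smooth.
\end{proposition}

\begin{proof}
After an \'etale base change and shrinking, choose a section of $\cU^\circ\to B$ whose projection $\sigma:B\to\cX^\circ$ sends $B^*$ into $\cX'$. Then $\cY:=\sigma^*\cU$ is smooth and projective over $B$, with connected fibres and a section. For $b\neq0$, the fibre $Y_b$ is a flag bundle over $C_b$.

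Let $a:\cY\to\cA$ be the relative Albanese morphism. The abelian scheme $\cA$ has relative dimension $g$. Over $B^*$, the image of $a$ is $\cC^*$, embedded in its Jacobian. Hence $\Sigma:=a(\cY)$ is an irreducible surface birational to $\cC$ over $B$. Its special fibre is supported on $a(Y_0)$, which is irreducible and generates $A_0$. Thus $a(Y_0)$ is a curve of geometric genus at least $g$.

The special fibre of the normalization of $\Sigma$ therefore has a component of geometric genus at least $g$. The surface $\cC$ has at worst singularities of type $A$, so all exceptional curves over it are rational. Consequently this component is birational to a component of $C_0$. A stable curve of arithmetic genus $g$ with such a component is smooth.
\end{proof}

By Proposition~\ref{prop:family}(2), the point at which a Hecke curve modifies the bundle defines a rational map $\cU\dashrightarrow\cC$ over $B$. It is a morphism, since $\cU$ is smooth and the fibres of $\cC\to B$ contain no rational curves. Together with $\ev$, it gives a projective surjective morphism
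$$\pi:\cU^\circ\to\cC\times_B\cX^\circ.$$

\subsection{Extending the universal bundle}
Let $\eta$ be the generic point of $C_0\times X_0$, and let $A$ be the local ring of $\cC\times_B\cX$ at $\eta$. This is a discrete valuation ring with uniformizer $t$. Let $V$ be the fibre of $\cE^*$ over the fraction field of $A$, and let $\cF\to\Spec A$ be the base change of $\pi$. Its generic fibre is $\Fl(V)$.

\begin{proposition}\label{prop:lattice}
There is an $A$-lattice $\Lambda\subset V$ such that the identification of generic fibres extends to an isomorphism $\cF\cong\Fl(\Lambda)$.
\end{proposition}

\begin{proof}
The source and target of $\pi$ are smooth over $B$. By generic smoothness on the special fibres, $\pi$ is smooth over a neighbourhood $W$ of $\eta$. In particular, $\cF$ is smooth over $A$ with connected fibres, and restriction to the generic fibre identifies $\Pic(\cF)$ with $\Pic(\Fl(V))$.

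By Lemma~\ref{lem:hecke}(3), the restriction of $\cT$ to $\Fl(V)$ is $\cO(-1,-1)$. Hence $\omega_{\cF/A}\cong\cT^{\otimes m}$, where $m=r-1$. Shrink $W$ so that this isomorphism holds over $W$ and so that $\tau$ is finite on the fibres of $\pi$ over $W$. Every closed fibre $Y$ over $W$ is then a Fano manifold of dimension $2m-1$, with canonical class divisible by $m$, which is diffeomorphic to $\Fl(\CC^r)$.

We claim that $Y\cong\Fl(\CC^r)$. This is clear for $m=1$. For $m\geq2$ we have $b_2(Y)=2$, so $Y$ is not a projective space and its index is exactly $m$. By Wi\'sniewski's theorem \cite{Wis91}, a Fano manifold of dimension $2m-1$, index $m$, and Picard number at least two is one of
$$\Fl(\CC^{m+1}),\qquad\PP^{m-1}\times Q^m,\qquad\PP_{\PP^m}\bigl(\cO(-2)\oplus\cO(-1)^{\oplus(m-1)}\bigr).$$
The last two are projectivizations of split bundles of rank $m$. On each of them, some product of $m$ nonzero classes in $H^2(-,\RR)$ vanishes. On the flag variety, the only relation of degree $m$ between the two hyperplane classes is
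$$\sum_{i=0}^m(-h_1)^ih_2^{m-i}=0.$$
For $m\geq2$ this binary form has a nonreal root, so it is not a product of real linear forms. This proves the claim.

The flag variety is infinitesimally rigid, so $\pi$ is \'etale-locally trivial over $W$. Let $\cH_1,\cH_2$ be the line bundles on $\cF$ extending the two hyperplane bundles on $\Fl(V)$. After an \'etale extension of $A$ which trivializes $\cF$, they become the two hyperplane bundles on the constant flag scheme, since this can be checked on the generic fibre. Set $\Lambda:=H^0(\cF,\cH_1)^\vee\subset V$ and $\Lambda':=H^0(\cF,\cH_2)^\vee\subset V^\vee$. If $r=2$, then $\cF=\PP(\Lambda)$. If $r\geq3$, then $\cF$ is a divisor of bidegree $(1,1)$ in $\PP(\Lambda)\times\PP(\Lambda')$ which is smooth over $A$. Its equation is therefore a perfect pairing. This pairing is a scalar multiple of the natural one, so $\cF=\Fl(\Lambda)$.
\end{proof}

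\begin{definition}
Let $\cE$ be the reflexive sheaf on $\cC\times_B\cX$ which restricts to $\cE^*$ over $B^*$ and has stalk $\Lambda$ at $\eta$.
\end{definition}

Over $B^*$, the maps $\delta_p$ assemble into a homomorphism $\delta:\cEnd_0(\cE^*)\otimes T_{\cC/B}\to T_{\cX/B}$ on $\cC^*\times_B\cX^*$, where pullbacks are understood.

\begin{lemma}\label{lem:delta}
For some integer $c$, the map $t^c\delta$ extends to a homomorphism
$$\delta':\cEnd_0(\cE)\otimes T_{\cC/B}\to T_{\cX/B}$$
on $\cC\times_B\cX$ with the following property. Over any field extension of $\kappa(\eta)$, and for any nilpotent endomorphism $N$ of rank one, the vector $\delta'(N)$ is nonzero. It spans the line $\tau(u)$, where $u$ is the point of $\cF=\Fl(\Lambda)$ given by the flag $\im N\subseteq\ker N$.
\end{lemma}

\begin{proof}
On the generic fibre of $\cF$, Lemma~\ref{lem:hecke}(3) gives an isomorphism $\cO(-1,-1)\otimes T_{\cC/B}\cong\cT$, under which $d\ev$ is the restriction of $\delta$. After multiplication by a suitable power $t^c$, it extends to an isomorphism over $\cF$. The map $d\ev$ vanishes nowhere on $\cF$ by Theorem~\ref{thm:tangent}. Since $H^0(\Fl(\Lambda),\cO(1,1))=\fsl(\Lambda)^\vee$, the map $t^c\delta$ is regular at $\eta$ and has the stated property there. It is now regular in codimension one, and its target is locally free, so it is regular everywhere.
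\end{proof}

\section{The global deformation theorem}\label{sec:theorem}
In this section, we keep Setup~\ref{setup} and the notation of Section~\ref{sec:limit}. We show that the generic minimal rational curve on $X_0$ is a Hecke curve for $\cE$, and then deduce the main results.

\subsection{Restricting to the generic minimal rational curve}
Let $D$ be the strict henselization of the local ring of $\cK$ at the generic point of $\cK_0$. It is a discrete valuation ring with uniformizer $t$. Write $K$ for its fraction field and $\kappa$ for its residue field, which is algebraically closed. Put
$$\cR:=\cU\times_\cK\Spec D\cong\PP^1_D,\qquad R:=\cR_\kappa,\qquad P:=\cC\times_B\cR=\cC_D\times_D\cR.$$
The scheme $P$ is regular of dimension three. The evaluation map $f:\cR\to\cX$ is flat, so
$$\cG:=(\mathrm{id}\times f)^*\cE$$
is a reflexive sheaf on $P$. Let $y$ be the generic point of $R$, and let $\xi$ be the generic point of the special fibre of $P$. Then $y$ lies over the generic points of $\cU_0$ and $X_0$, and $\xi$ lies over $\eta$.

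The generic point of $\cR$ maps into $\cX'$. By Proposition~\ref{prop:sun} and Lemma~\ref{lem:hecke}(1), the bundle $\cG_K$ is a Hecke family. After tensoring $\cG$ by a line bundle from $\cR$, we have an exact sequence
\begin{equation}\label{eq:generic-hecke}
0\to\cG_K\to\pr^*E'_K\to\cO_{\{p_K\}\times\cR_K}(1)\to0,
\end{equation}
where $\pr:P\to\cC_D$ is the projection. The point $p_K$ extends to a section $p$ of $\cC_D\to\Spec D$.

Let $O$ be the local ring of $\cC_D$ at the generic point $\zeta$ of its special fibre. The restriction of $\cG$ to the regular two-dimensional scheme $\Spec O\times_D\cR\cong\PP^1_O$ is reflexive, and hence locally free. The next lemma says that the lattice $\Lambda$ is constant along the curve.

\begin{lemma}\label{lem:horizontal}
The restriction of $\cG$ to $\PP^1_O$ is trivial.
\end{lemma}

\begin{proof}
It is trivial on the generic fibre by \eqref{eq:generic-hecke}. Write its restriction to the special fibre $R_{\kappa(\zeta)}$ as $\bigoplus_{i=1}^r\cO(a_i)$, with $a_1\geq\dots\geq a_r$ and $\sum a_i=0$. By cohomology and base change, it suffices to show that all $a_i$ vanish.

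Suppose not. Then $\cN:=\cHom(\cO(a_r),\cO(a_1))$ has degree at least two. It is a line subbundle of $\cEnd_0(\cG)|_{R_{\kappa(\zeta)}}$ whose nonzero vectors are nilpotent of rank one. Trivializing $T_{\cC/B}$ at $\zeta$, we obtain from Lemma~\ref{lem:delta} a homomorphism
$$\delta':\cN\to(f^*T_{X_0})|_{R_{\kappa(\zeta)}},$$
which is nonzero at $\xi$. By Theorem~\ref{thm:tangent}(2), it factors through the tangent bundle of $R$.

The line $\cN_\xi$ defines a $\kappa(\xi)$-point $u$ of $\Fl(\Lambda)=\cF$, and hence of $\cU_0$. By Lemma~\ref{lem:delta}, its image $\tau(u)$ is the tangent direction of $R$ at $y$. This is a point of $\PP(T_{X_0})$ defined over the subfield $\kappa(y)\subset\kappa(\xi)$. Since $\tau$ is finite over the generic point of $X_0$, the point $u$ is algebraic over $\kappa(y)$. So is its image in $C_0$. But $\kappa(\xi)$ is the function field of the curve $C_0\times\Spec\kappa(y)$, and this image is its tautological point. This is a contradiction.
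\end{proof}

By the lemma, $H^0(\PP^1_O,\cG)$ is an $O$-lattice in the generic fibre of $E'_K$. Let $E'$ be the corresponding reflexive extension of $E'_K$ to the regular surface $\cC_D$. It is a vector bundle.

\begin{lemma}\label{lem:dichotomy}
One of the following holds.
\begin{enumerate}
\item The sheaf $\cG$ is locally free, and \eqref{eq:generic-hecke} extends to an exact sequence
\begin{equation}\label{eq:integral-hecke}
0\to\cG\to\pr^*E'\to\cO_{p\times_D\cR}(1)\to0.
\end{equation}
\item The sheaf $\cG$ fails to be locally free at exactly one point of $P$, and this point is closed.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:horizontal} and the choice of $E'$, the first map of \eqref{eq:generic-hecke} is an isomorphism at $\xi$. It therefore extends to an injection $\cG\to\pr^*E'$. Let $\cQ$ be its cokernel. Since $\cG$ is reflexive and $\pr^*E'$ is locally free, all associated points of $\cQ$ have codimension one. As $\cQ_\xi=0$, the sheaf $\cQ$ has no $t$-torsion, and so it embeds in $\cQ[1/t]$.

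Identify $p\times_D\cR$ with $\cR$. Then $\cQ$ is the subsheaf of $\cO_\cR(1)[1/t]$ generated by the image $\Gamma$ of
$$p^*E'\to H^0(\cR,\cO(1))\otimes_DK.$$
This map becomes surjective after inverting $t$, so $\Gamma$ is a lattice of rank two. By the theory of elementary divisors, after rescaling by a power of $t$ there are homogeneous coordinates $v,w$ on $\cR$ such that
$$\Gamma=Dv\oplus Dt^ew,\qquad e\geq0.$$

If $e=0$, then $\cQ=\cO_\cR(1)$, and we are in case (1). Suppose $e>0$. Then $\cQ$ is invertible on $\cR$ except at the closed point $v=t=0$, where it is isomorphic to the ideal $(v/w,t^e)$. At that point it has depth one, hence projective dimension two over $\cO_P$, so $\cG$ is not locally free there. At every other point $\cQ$ has projective dimension at most one, so $\cG$ is locally free. This is case (2).
\end{proof}

\begin{proposition}\label{prop:no-bubble}
Case \textup{(1)} of Lemma~\ref{lem:dichotomy} holds. In particular, the restriction of $\cG$ to the special fibre of $P$ is a Hecke family.
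\end{proposition}

\begin{proof}
Let $\Xi\subset C_0\times X_0$ be the locus where $\cE$ is not locally free. Since $\cE$ is reflexive on a smooth variety of dimension $n+2$, we have $\dim\Xi\leq n-1$. Its image in $X_0$ is thus a proper closed subset. Let $Z$ be the reduced divisor, possibly empty, formed by the codimension-one components of this image.

By flatness, the locus where $\cG$ is not locally free is the inverse image of $\Xi$. Also by flatness, every point of $R$ maps to a point of codimension at most one in $X_0$. Hence the projection of this locus to $R$ is exactly the support of $f^*Z$.

The divisor $\ev^*Z$ on $\cU_0$ is reduced because $\ev$ is smooth. In characteristic zero, its restriction $f^*Z$ to the geometric generic fibre of $\cU_0\to\cK_0$ is again reduced. In case (2) we would therefore have $\deg f^*Z=1$. This contradicts \eqref{eq:divisible}, since $r\geq2$.
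\end{proof}

\subsection{Proving the deformation theorem}
Since $\cC$ is smooth over $B$, the line bundle $\cL$ extends to $\cC$. We denote the extension by $\cL$ and its special fibre by $L_0$. The special fibre of $\cC\times_B\cX$ is an irreducible principal divisor, so $\det\cE$ is the tensor product of $\cL$ with a line bundle from $\cX$.

Let $x$ be the generic point of $X_0$. It is not in the image of $\Xi$, so $\cE$ is a family of vector bundles with determinant $\cL$ over a neighbourhood of $x$ in $\cX$. Write $E_x$ for the resulting bundle on $C_x:=C_0\times\Spec\kappa(x)$.

\begin{proposition}\label{prop:versal}
The Kodaira--Spencer map $\rho:T_{X_0}\otimes\kappa(x)\to H^1(C_x,\cEnd_0(E_x))$ is surjective.
\end{proposition}

\begin{proof}
Applied to \eqref{eq:integral-hecke}, the formulas \eqref{eq:flag} define subbundles $\ell\subseteq H$ of $\cG|_{p\times_D\cR}$. They give a morphism from $\Spec\cO_{\cR,y}$ to the flag bundle of $\cE$ over its locally free locus. A second such morphism is induced by $\cR\to\cU$ and the isomorphism $\cF\cong\Fl(\Lambda)$. The two agree at the generic point, by the definition of the isomorphism in Proposition~\ref{prop:family}(2). Since the flag bundle is separated, they agree at $y$. The second morphism sends $y$ to the generic point of $\Fl(\Lambda/t\Lambda)$, because $y$ lies over the generic point of $\cU_0$. Thus the point $(p,\ell\subseteq H)$ attached to the Hecke family $\cG_\kappa$ at $y$ lies over the generic point of $\Fl(E_x)$.

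Let $\theta\in H^0(C_x,\cEnd_0(E_x)\otimes K_{C_x})$ annihilate the image of $\rho$ under Serre duality. The Kodaira--Spencer map of $\cG_\kappa$ at $y$ factors through $\rho\otimes\kappa(y)$. By Lemma~\ref{lem:hecke}(3), it follows that $\tr(\theta(p)N)=0$, where $N$ has image $\ell$ and kernel $H$. This equation holds at the generic point of $\Fl(E_x)$, so it holds on all of $\Fl(E_x)$. The nilpotent endomorphisms of rank one span $\fsl_r$, on which the trace pairing is nondegenerate. Hence $\theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The curve $C_0$ is smooth by Proposition~\ref{prop:curve}. By Proposition~\ref{prop:versal}, the classifying map from a neighbourhood of $x$ in $X_0$ to the stack of bundles of rank $r$ and determinant $L_0$ on $C_0$ is smooth at $x$. This stack is irreducible and its stable locus is open and nonempty. Hence $E_x$ is stable, and $X_0\dashrightarrow M_{C_0}(r,L_0)$ is dominant.

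Put $\cM:=M_{\cC/B}(r,\cL)$, which is smooth and projective over $B$. The sheaf $\cE$ extends the identification $\cX^*=\cM|_{B^*}$ to a morphism near $x$, sending $x$ to the generic point of the special fibre of $\cM$. The local rings at these two points are discrete valuation rings of the same field, and one dominates the other, so they are equal. Thus $\cX\dashrightarrow\cM$ is an isomorphism outside closed subsets of codimension at least two on both sides. We conclude as in Matsusaka--Mumford \cite{MM64}: both relative anticanonical bundles are ample, and
$$\cX=\operatorname{Proj}\bigoplus_{j\geq0}H^0(\cX,\omega_{\cX/B}^{-j})\cong\operatorname{Proj}\bigoplus_{j\geq0}H^0(\cM,\omega_{\cM/B}^{-j})=\cM.$$
In particular, $X_0\cong M_{C_0}(r,L_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Every fibre is K\"ahler with $b_2=1$ and $c_1\neq0$, so either its canonical or its anticanonical bundle is ample. Both conditions are open. Since $S$ is connected, all fibres are Fano. An analytic family is therefore locally pulled back from the open subscheme of a Hilbert scheme which parametrizes smooth subvarieties. It is thus enough to treat the algebraic case.

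Let $S'\subset S(\CC)$ be the set of points whose fibre is a moduli space of type $(g,r,d)$. Choose a family of pointed smooth curves over a scheme $T$ of finite type in which every curve of genus $g$ occurs. Let $\cM\to T$ be the relative moduli space whose determinant is $d$ times the marked point. Isomorphisms preserve the anticanonical polarization, so
$$I:=\Isom_{S\times T}(\cX\times T,S\times\cM)$$
is of finite type. Its image in $S$ is $S'$, which is therefore constructible. By \cite{NR75}, the set $S'$ is open in the classical topology. Hence it is Zariski open.

Suppose that $S'$ is not closed. Then there is a map from a smooth pointed curve $(B,0)$ to $S$ which sends $0$ outside $S'$ and whose restriction to $B^*$ lifts to $I$. After a finite base change, the resulting family of curves over $B^*$ has a stable model over $B$. Part (2) now shows that the image of $0$ lies in $S'$, a contradiction. Thus $S'$ is open and closed, and it is all of $S(\CC)$.
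\end{proof}

\subsection{Classification and smooth fillings}

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
The moduli spaces of type $(g,r,d)$ are deformation equivalent to one another because the moduli space of curves is connected. By Theorem~\ref{thm:main}(1), they form a full K\"ahler deformation class. The assignment is injective by the Torelli theorem \cite{MN68,Tyu70,NR75}.

For the last assertion, write $X_0\cong M_{C_0}(r,L_0)$. By \cite{NR75}, the family is induced near $0$ by a deformation $(C_b)$ of $C_0$. The Torelli theorem gives $C_b\cong C$ for $b\neq0$. Since the moduli space of curves is separated, $C_0\cong C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:filling}]
If $C_0$ is smooth, then $\cL$ extends and the relative moduli space is a smooth filling. The converse is Theorem~\ref{thm:main}(2), since the stable limit is unchanged by base change.

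If $C_0$ is of compact type, the local monodromy is trivial on $H^*(C_b,\ZZ)$. By Atiyah--Bott \cite{AB83}, the integral cohomology of the moduli space is torsion-free, and its rational cohomology is generated by the K\"unneth components of the characteristic classes of the universal projective bundle. These characteristic classes are monodromy invariant. Hence the monodromy on the cohomology of the moduli space is trivial.
\end{proof}

\end{document}
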